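\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\Pf}{\noindent {\bf Proof}}
\newcommand{\Rk}{\noindent {\bf Remark}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tO}{\widetilde O}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Conical shrinking Ricci solitons on four-manifolds]{Infinitely Many Asymptotically Conical Shrinking Ricci Solitons on Four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $k$ we construct a complete, simply-connected, asymptotically conical gradient shrinking Ricci soliton of dimension four with $b_2=k$ and holonomy $SO(4)$. The construction balances a ring of $k$ Taub-NUT centers against one center of the opposite orientation. As applications, the Ricci flow on closed four-manifolds has infinitely many topologically distinct noncompact singularity models, and nonflat four-dimensional shrinking solitons can have arbitrarily small scalar curvature.
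\end{abstract}
\maketitle

\section{Introduction}

On an oriented Riemannian four-manifold the two-forms split as $\wedge^+\oplus\wedge^-$, and the diagonal blocks of the curvature operator are $\mathfrak R^{\pm}=\frac{R}{12}+W^{\pm}$. A complete metric $g$ is a \textit{gradient shrinking Ricci soliton}, or \textit{shrinker}, if
\[
\Ric+\nabla^2f=\lambda g
\]
for a function $f$ and a constant $\lambda>0$. Shrinkers model the finite time singularities of the Ricci flow, and much work has gone into classifying them in dimension four through the two halves of the curvature.

Wu \cite{Wu} derived a Weitzenb\"ock formula for $W^{\pm}$ that applies to shrinkers. He also showed that a compact shrinker with $\delta W^+=0$ and two-nonnegative $\mathfrak R^+$ is round or K\"ahler-Einstein. Wu, Wu, and Wylie \cite{WWW} treated the first condition alone, and Cao and Xie \cite{CX} studied the second.

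The noncompact examples in the literature form a short list: $\RR^4$, quotients of $S^3\times\RR$ and $S^2\times\RR^2$, the soliton of Feldman, Ilmanen, and Knopf \cite{FIK}, and the soliton of Bamler, Cifarelli, Conlon, and Deruelle \cite{BCCD}. Each is K\"ahler or locally symmetric (see also the introduction of \cite{Iso}), and in the K\"ahler case the list is complete \cite{CDS,BCCD,LW}. For conical ends this reads as follows.

\begin{thm}[\cite{CDS}]
A K\"ahler shrinker of real dimension four whose scalar curvature tends to zero at infinity is flat or is the Feldman-Ilmanen-Knopf soliton.
\end{thm}

In this paper we show that without the K\"ahler condition there is no finite list, even of topological types.

\begin{thm}\label{main}
For every sufficiently large integer $k$ there is a simply-connected noncompact four-dimensional shrinker $(M_k,g_k,f_k)$ with the following properties.

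(1). $b_2(M_k)=k$, and $g_k$ has an effective isometric circle action.

(2). $M_k$ has one end, diffeomorphic to $\RR\times S^3/\mathbb Z_{k-1}$. The curvature decays quadratically, and $g_k$ is smoothly asymptotic to a cone.

(3). Neither $\mathfrak R^+$ nor $\mathfrak R^-$ is two-nonnegative, and the holonomy group is $SO(4)$. In particular $g_k$ is not K\"ahler.
\end{thm}

\Rk: Non-K\"ahler conical shrinkers in dimensions at least five were found by Angenent and Knopf \cite{AK}. Compact positive Einstein four-manifolds with large $b_2$ were recently constructed by Li and Sun \cite{LS} and by Ozuch \cite{Oz}, using torus symmetry and a deformation of cone angles. Our method is different. It gives no explicit threshold for $k$, and by (3) it leaves open the classification of shrinkers with two-nonnegative $\mathfrak R^+$.

\

Stolarski \cite{St} proved that every asymptotically conical shrinker models a finite time singularity of a Ricci flow on some closed manifold. Hence we get

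\begin{coro}
Infinitely many pairwise non-homeomorphic noncompact shrinkers occur as singularity models of Ricci flows on closed four-manifolds.
\end{coro}

Munteanu and M.-T. Wang \cite{MMT} showed that an $n$-dimensional shrinker with $\lambda=\frac12$ and $|\Ric|\le\frac1{100n}$ is flat. There is no such gap for the scalar curvature.

\begin{thm}\label{scalar}
Normalized by $\lambda=\frac12$, the shrinkers of Theorem \ref{main} satisfy $0<R\le k^{-1/2}$ everywhere.
\end{thm}

We now describe the construction. One would like to resolve the vertex of the flat shrinker $\RR^4/\mathbb Z_k$ by a small hyperk\"ahler metric of Gibbons and Hawking \cite{GH}. This is obstructed by the infinitesimal deformation $\kappa$ that comes from scaling. The obstruction was found by Biquard \cite{Biq} for Einstein orbifolds and studied by Deruelle and Ozuch \cite{DO} for solitons.

We place the $k$ centers on a circle and insert, in the middle, one Taub-NUT center of the opposite orientation. The extra center contributes $-8\pi^2$ to the total scalar curvature, and the obstruction becomes the equation
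\[
\lambda\int|\kappa|^2=8\pi^2+o(1),\qquad\text{where}\quad \int|\kappa|^2\sim2\pi^2k^3 .
\]
Its solution $\lambda\sim4k^{-3}$ is positive, and the small parameter of the gluing is $1/k$.

Several ingredients have precedents. Brendle and Kapouleas \cite{BK} showed that hyperk\"ahler pieces of opposite orientations interact and drive the Ricci flow. Foscolo \cite{Fo} glued Taub-NUT metrics into collapsed Gibbons-Hawking spaces. The description of $\kappa$ by a Poisson equation is that of Biquard and Hein \cite{BH}. The main work here is a linear estimate that loses only powers of $\log k$ as the topology grows. It rests on the Weitzenb\"ock formula for anti-self-dual forms, which reduces the problem to Hardy inequalities on $\RR^3$.

Section 2 constructs the approximate soliton, and Section 3 inverts the linearized equation. In Section 4 we solve the nonlinear equation and prove Theorems \ref{main} and \ref{scalar}. The Hardy inequalities are proved in the appendix.

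\section{Gibbons-Hawking Metrics and the Approximate Soliton}

We begin with conventions. For a vector field $X$ and a symmetric two-tensor $T$ we write
\[
\delta^*X=\tfrac12\mathcal L_Xg,\qquad \overline T=T-\tfrac12(\tr T)g,\qquad LT=\nabla^*\nabla T-2\mathring RT,
\]
where the curvature action satisfies $\mathring Rg=\Ric$. On $\RR^3$ we write $r=|x|$, and $\partial$, $\Delta_0$ for the Euclidean derivative and Laplacian. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_a=\chi(r/a)$.

The integer $k$ is large, and positive constants $c,C$ do not depend on it. \textit{Powers of $\log k$ are ignored}: $a\lesssim b$ and $a=\tO(b)$ mean $|a|\le C(\log k)^Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$.

Let $P\subset\RR^3$ be finite, and let $U$ be harmonic off $P$ with a pole $\pm\frac1{2|x-p|}$ at each $p\in P$. There is a circle bundle over $\RR^3\setminus P$ with a connection form $\theta$ of period $2\pi$ such that $d\theta=*dU$. Adding a fixed point over each $p$ gives a smooth four-manifold. Near that point, $x-p$ is the Hopf map of a coordinate $y\in\RR^4$, with $|x-p|=\frac12|y|^2$. If $H>0$ and $H-\frac1{2|x-p|}$ is smooth near each $p$, then
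\begin{equation}\label{ansatz}
g=H\,dx^2+H^{-1}\theta^2
\end{equation}
is a smooth metric. On circle-invariant functions, its Laplacian is $H^{-1}\Delta_0$ and its volume element is $2\pi H\,dx$. The standard curvature formulas for circle bundles give
\begin{equation}\label{curv}
\begin{split}
R&=-\frac{\Delta_0H}{H^2}+\frac{|\partial H|^2-|\partial U|^2}{2H^3},\\
|\Ric|&\le C\Big(\frac{|\Delta_0H|}{H^2}+\frac{|\partial(H+U)|\,|\partial(H-U)|}{H^3}\Big).
\end{split}
\end{equation}
The metric is hyperk\"ahler where $H=U$. It is hyperk\"ahler for the opposite orientation where $H+U$ is constant.

We choose $P=\{x_0,x_1,\dots,x_k\}$ with $x_0=0$ and
\[
x_j=\tfrac k2\big(\cos\tfrac{2\pi j}k,\ \sin\tfrac{2\pi j}k,\ 0\big),\qquad 1\le j\le k,
\]
and set
\[
V_j=\frac1{2|x-x_j|},\qquad V=\sum_{j=1}^kV_j,\qquad U=V-V_0 .
\]
Call the resulting manifold $M$. It deformation retracts onto the wedge of $k$ two-spheres lying over the segments $[0,x_j]$. So it is simply-connected and $b_2(M)=k$.

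Let $d$ be the Euclidean distance to $P$, and $s$ the distance to $\{x_1,\dots,x_k\}$. Then $V(0)=1$, $\partial V(0)=0$, $|\partial^jV|\le C_jVs^{-j}$, and
\[
c(1+s^{-1})\le V\le C(\log k+s^{-1})\ \ (r\le4k),\qquad ck/r\le V\le Ck/r\ \ (r\ge k).
\]
Define
\[
H=U+2\chi_{k/8}V_0,\qquad u=\sum_{j=1}^k|x-x_j|-(1-\chi_{k/8})r .
\]
Thus $H=V+V_0$ near the origin, while $H=U$ and $\Delta_0u=4H$ for $r\ge k/4$. The function $u$ is smooth on $M$.

Next we make the end exactly flat. Put $n=k-1$. For $r\ge k$, integrating $d\theta-*d\frac n{2r}$ along rays from infinity gives $\theta=\theta_\infty+A$, with $d\theta_\infty=*d\frac n{2r}$ and $|A|\le Ck^3r^{-3}$. The data $(\frac n{2r},\theta_\infty)$ define the flat cone $\RR^4/\mathbb Z_n$, with radius $\rho=\sqrt{2nr}$. The triple $(H,\theta,u)$ differs from $(\frac n{2r},\theta_\infty,nr)$ by a relative error $O(k^2/r^2)$, with all scale-invariant derivatives. We interpolate between the two triples using $\chi_{k^2/2}$ and keep the same letters.

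Let $g_0$ be the resulting metric \eqref{ansatz}. For $r\ge k^2$ it is flat and $u=\frac12\rho^2$. Put
\[
\kappa=\nabla^2u-g_0,\qquad f=\lambda u,\qquad \lambda\in[2k^{-3},8k^{-3}].
\]
All estimates below are uniform in $\lambda$. Unless stated otherwise, geometric quantities refer to $g_0$.

Let $\Gamma\subset O(3)$ be the full symmetry group of $P$. It fixes no nonzero vector, and the stabilizer of $x_j$, $j\ge1$, fixes only multiples of $x_j$. Each $\gamma\in\Gamma$ lifts to isometries of $g_0$ that send $\theta$ to $(\det\gamma)\theta$. A tensor is called \textit{invariant} if it is preserved by all these lifts, which include the circle action. In the coframe $(H^{-1/2}\theta,\ H^{1/2}dx_a)$ an invariant tensor is a $\Gamma$-equivariant function on $\RR^3\setminus P$.

We will use three weights,
\[
w=\frac{1+d}{(1+r/k)^{1/2}\log k},\qquad \varpi=(1+r)^{-1/2}+k^{-1},\qquad \sigma=1+\frac k{1+s}.
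\]
Thus $w\approx1+d$ for $r\le k$, and $w\approx\sqrt{kr}$ for $r\ge k$. Moreover $Hw^{-2}\approx d^{-1}(1+d)^{-1}$.

\begin{lemma}\label{bounds}
For each $j\ge0$ the following hold.

(1). $|\nabla^j\Rm|\le C_jw^{-2-j}$. Where $d\le1$, the injectivity radius is at least $w$.

(2). $w^j|\nabla^j\Ric|\lesssim k^{-2}(1+r)^{-1}$ for $r\le k/4$, and $w^j|\nabla^j\Ric|\lesssim k^{-2}w^{-2}$ for $k^2/2\le r\le k^2$. Elsewhere $\Ric=0$.

(3). $|\nabla^{j+1}u|\lesssim\sigma w^{1-j}$. For $r\ge k$ we have $w^j|\nabla^j\kappa|\lesssim k^2/r^2$, and $\kappa=0$ for $r\ge k^2$. At $x_1,\dots,x_k$ we have $|\kappa|\ge ck$.

(4). $\tr\kappa$, $\dv\kappa$ and $L\kappa$ vanish for $k/4\le r\le k^2/2$. For $r\le k/4$,
\[
|\tr\kappa|+w|\nabla\tr\kappa|+w|\dv\kappa|\lesssim(1+r)^{-1}.
\]
\end{lemma}

\Pf. The derivatives of order $j$ of $H$, and of order $j-1$ of $d\theta$, are bounded by $C_jHd^{-j}$. So after unwrapping the circle, $g_0$ has bounded geometry at scale $d\sqrt H$. On the unit ball about $x_i$, $i\ge1$, the function $H-V_i$ is a constant of order $\log k$ plus a function with bounded derivatives. Hence $g_0$ is modeled there on a Taub-NUT metric of scale $(\log k)^{-1/2}$. On $r\le1$ it is $O(k^{-2})$-close to the Taub-NUT metric with $H=1+V_0$. All these scales exceed $w$, which proves (1).

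Part (2) follows from \eqref{curv} and its derivatives, since $|\partial V|\le Cr/k^2$ for $r\le k/4$.

For (3), we have $|\partial^{j+1}u|\le C_jks^{-j}$ and $\partial u(0)=0$, and at infinity we compare with the cone. The Euclidean gradient of $u-|x-x_i|$ at $x_i$ is radial, of length $\sum_{l=1}^{k-1}\sin\frac{\pi l}k+O(1)\ge ck$. The coordinates $x-x_i$ are fixed nondegenerate quadratic forms in $y$, so $|\kappa(x_i)|\ge ck$.

For (4), use $\tr\kappa=H^{-1}\Delta_0u-4$ and $\dv\kappa=d\tr\kappa+\Ric(\nabla u)$. On a Ricci-flat region $Lg_0=0$ and $L\nabla^2u=-\nabla^2\Delta u$. \qed

\

The following two integrals will determine $\lambda$.

\begin{lemma}\label{integrals}
We have
\[
\int_{r\le k/4}R=-8\pi^2+O(k^{-1}),\qquad\int_M\chi_{k^{3/2}}|\kappa|^2=2\pi^2k^3+\tO(k^{5/2}).
\]
\end{lemma}

\Pf. Put $\phi=\chi_{k/8}V_0$. By \eqref{curv} the first integral is
\[
4\pi\int_{\RR^3\setminus0}\Big(-\frac{\Delta_0\phi}H+\frac{\partial\phi\cdot\partial(V+\phi-V_0)}{H^2}\Big)dx .
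\]
Replacing $H$ and $V+\phi-V_0$ by $V$ changes this by $O(k^{-1})$. What remains is
\[
-4\pi\int_{\RR^3\setminus0}\dv(V^{-1}\partial\phi)\,dx=-\frac{8\pi^2}{V(0)}=-8\pi^2 .
\]

For the second integral let $F=\frac12|\nabla u|^2-u$. Then $\kappa(\nabla u)=\nabla F$, and
\[
|\kappa|^2=\Delta F-(\dv\kappa)(\nabla u)-\tr\kappa .
\]
By Lemma \ref{bounds} the last two terms contribute $\tO(k^2)$. For $k\le r\le k^2/2$,
\[
u=nr+\frac qr+O(k^4r^{-2}),\qquad q=\frac12\sum_j\Big(|x_j|^2-\frac{(x_j\cdot x)^2}{r^2}\Big).
\]
The spherical means of $q$ and $U$ are $k^3/12$ and $\frac n{2r}$. So the spherical mean of $F=\frac{|\partial u|^2}{2U}-u$ is $-\frac{k^3}{4r}+O(k^4r^{-2})$, and this expansion can be differentiated. The flux of $\nabla F$ through a level set of $r$ is therefore $2\pi^2k^3+O(k^4/r)$. The claim follows. \qed

\

The next lemma is proved in the appendix. Let $D_j$ be the Euclidean unit ball about $x_j$.

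\begin{lemma}\label{hardy}
(1). The Newtonian potential $B$ of $d^{-1}(1+d)^{-1}1_{\{r\le k^2\}}$ satisfies $0<B\lesssim1$.

(2). $\int d^{-2}\xi^2\,dx\lesssim\int|\partial\xi|^2dx$ for $\xi\in\dot H^1(\RR^3)$.

(3). If $\xi$ has mean zero on each of $D_1,\dots,D_k$, then
\[
\int_{r\le2k}\frac{\xi^2}{s^2(1+s)^2}\,dx\le C\int_{r\le2k}\frac{|\partial\xi|^2}{(1+s)^2}\,dx .
\]
\end{lemma}

\section{Weitzenb\"ock Formula and the Linearized Equation}

The linearized soliton operator is $L_f=L+\nabla_{\nabla f}$. For invariant symmetric two-tensors put
\[
Q(h)=\int_M\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)e^{-f},\qquad N(h)=\int_Mw^{-2}|h|^2e^{-f}.
\]
Let $\EE$ be the completion of the compactly supported invariant tensors in the norm
\[
\|h\|_{\EE}^2=\int_M|\nabla h|^2e^{-f}+N(h).
\]
In the coframe of Section 2,
\begin{equation}\label{Qframe}
Q(h)=2\pi\int_{\RR^3}\big(|\partial h|^2+\mathfrak a(h,\partial h)+\mathfrak b(h,h)\big)e^{-f}dx .
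\end{equation}
Here $\mathfrak a$ is linear in $\partial H/H$ and $d\theta/H$. The coefficient $\mathfrak b$ is quadratic in these and linear in $\partial^2H/H$ and $\partial d\theta/H$. So $|\mathfrak a|\le C/d$ and $|\mathfrak b|\le C/d^2$. Kato's inequality and the classical Hardy inequality on the balls $D_j$ give
\begin{equation}\label{norm}
\|h\|_\EE^2\approx\int_{\RR^3}\big(|\partial h|^2+d^{-2}|h|^2\big)e^{-f}dx .
\end{equation}
In particular, tensors vanishing near $P$ are dense in $\EE$.

On a hyperk\"ahler background the form $Q$ is a sum of squares.

\begin{lemma}\label{weitz}
Suppose $H=U>0$ in \eqref{ansatz} and $f=0$. A circle-invariant symmetric two-tensor $h$ corresponds to a function $\tau$ and three one-forms $\varphi_1,\varphi_2,\varphi_3$ on $\RR^3\setminus P$. Up to universal positive factors in the two terms,
\[
Q(h)=\int|\partial\tau|^2dx+\sum_a\int\Big(|\curl\varphi_a|^2+\big|U^{-2}\dv(U^2\varphi_a)\big|^2\Big)dx
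\]
for $h$ of compact support. Under symmetries, $\varphi=\sum_a dx_a\otimes\varphi_a$ transforms as a two-tensor on $\RR^3$.
\end{lemma}

\Pf. The forms $\omega_a=dx_a\wedge\theta+U*dx_a$ are parallel and span $\wedge^+$. Since trace-free symmetric tensors are $\wedge^+\otimes\wedge^-$, we can write
\[
h=\tau g+\sum_a\omega_a\circ\beta_a,\qquad \beta_a=\varphi_a\wedge\theta-U*\varphi_a\in\wedge^- .
\]
As $\Ric=0$ and $W^+=0$,
\[
L(\omega_a\circ\beta_a)=\omega_a\circ(\nabla^*\nabla-2W^-)\beta_a .
\]
By the Weitzenb\"ock formula, $\nabla^*\nabla-2W^-$ is the Hodge Laplacian on $\wedge^-$. Its quadratic form is a constant multiple of $\int|d\beta_a|^2$. Finally
\[
d\beta_a=d\varphi_a\wedge\theta-U^{-1}\dv(U^2\varphi_a)\,dx_1\wedge dx_2\wedge dx_3,
\]
which gives the formula. Under a lift of $\gamma\in O(3)$, both $\omega_a$ and $dx_a\wedge\theta-U*dx_a$ transform as $(\det\gamma)\,dx_a$. The two signs cancel in $\varphi$. \qed

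\

We cover $M$ by the three regions
\[
\Omega_1=\{r\le2k^{1/2}\},\quad\Omega_2=\{k^{1/2}\le r\le2k^{3/2}\},\quad\Omega_3=\{r\ge k^{3/2}\}.
\]

\begin{lemma}\label{models}
We have $\|h\|_\EE^2\lesssim Q(h)$ for all $h\in\EE$ supported in $\Omega_1$. For $i=2,3$, the same holds for $h$ supported in $\Omega_i$ and lying in the kernel of one continuous linear functional $\ell_i$.
\end{lemma}

\Pf. Keeping the components of $h$ fixed, we replace $(H,d\theta,f)$ on $\Omega_1,\Omega_2,\Omega_3$ respectively by
\[
(1+V_0,\ -{*dV_0},\ 0),\qquad(V,\ *dV,\ 0),\qquad(\tfrac n{2r},\ *d\tfrac n{2r},\ \lambda nr).
\]
This changes $d\,\mathfrak a$, $d^2\mathfrak b$ and $f$ by $O(k^{-1/2})$. By \eqref{Qframe} and \eqref{norm}, it changes $Q(h)$ by $\tO(k^{-1/2})\|h\|_\EE^2$. So it suffices to treat the three models.

\

(1). The first model is Taub-NUT. After reversing $\theta$, Lemma \ref{weitz} applies with $U=1+V_0$, so $Q\ge0$. The energy $\int|\nabla h|^2$ is equivalent to $\int(|\partial h|^2+r^{-2}|h|^2)dx$. Since the curvature decays cubically, $Q$ is a compact perturbation of it. Thus $Q$ is coercive on the circle-invariant tensors orthogonal to its null space.

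A null tensor is smooth and tends to zero at infinity. It has $\tau=0$ and $\varphi_a=\partial v_a$, where $Uv_a$ is harmonic off the origin. As $v_a$ is bounded near $0$ and is $o(r)$ at infinity, $\varphi_a=c_a\partial(1/U)$ for some $c\in\RR^3$. The group $\Gamma$ fixes no nonzero $c$. Hence invariant tensors are orthogonal to the null space, and the estimate holds with a constant independent of $k$.

\

(2). In the second model we may assume, by density, that $h$ is smooth and vanishes near $P$. Here $\|\cdot\|$ denotes the norm of $L^2(\RR^3)$. It is enough to prove
\begin{equation}\label{goal}
\|\varphi/s\|^2\lesssim Q(h).
\end{equation}
Indeed, $\tau$ is controlled by Lemma \ref{hardy}(2). Then \eqref{Qframe}, whose coefficients are now bounded by $C/s$ and $C/s^2$, controls $\|\partial h\|$, and Lemma \ref{hardy}(2) controls $\|h/d\|$.

Take the Helmholtz decompositions $\varphi_a=\partial v_a+A_a$, with $\dv A_a=0$ and $v_a\to0$ at infinity. Then $\|A_a/s\|\lesssim\|\partial A_a\|=\|\curl\varphi_a\|$. So by Lemma \ref{weitz},
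\[
F:=V^{-2}\dv(V^2\partial v)\qquad\text{satisfies}\qquad\|F\|^2\lesssim Q(h),
\]
and we must show $\|\partial v/s\|\lesssim\|F\|$.

The vector field $v=(v_a)$ is $\Gamma$-equivariant, so $v(x_j)=bx_j$ for one real number $b$. Since $V$ is harmonic, $\Delta_0(Vv)=VF$ off the points $x_j$. Therefore
\[
Vv=\psi+b\sum_jx_jV_j,\qquad\Delta_0\psi=VF\ \text{ on }\RR^3,\qquad\psi\in\dot H^1 .
\]
With $u_1=\sum_{j\ge1}|x-x_j|$ we have $\sum_j x_jV_j=Vx-\frac12\partial u_1$. Thus
\[
v=bx+\frac\xi V,\qquad\xi=\psi-\frac b2\,\partial u_1 .
\]
Define $\ell_2(h)=x_1\cdot\int_{D_1}\xi\,dx$. If $\ell_2(h)=0$, then by symmetry $\xi$ has mean zero on every $D_j$, $j\ge1$.

We need three estimates for $\psi$. First, the classical Hardy inequality gives $\|V_j\psi\|\le\|\partial\psi\|$. Testing the equation against $\psi$ yields
\begin{equation}\label{psi1}
\|\partial\psi\|+\|\psi/r\|\le Ck\|F\|.
\end{equation}
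Second, $\|V\eta\|_{L^2(r\le4k)}\lesssim\|\eta\|_{H^1}$ for every function $\eta$. With \eqref{psi1}, this gives $\|\Delta_0(\chi_{2k}\psi)\|_{H^{-1}}\lesssim\|F\|$. Separating low and high frequencies, we write $\partial(\chi_{2k}\psi)=a'+a''$ with $\|\partial a'\|+\|a''\|\lesssim\|F\|$. Applying Lemma \ref{hardy}(2) to $a'$, we get
\begin{equation}\label{psi2}
\int_{r\le2k}(1+s)^{-2}|\partial\psi|^2dx\lesssim\|F\|^2 .
\end{equation}
Third, Green's formula and the Cauchy-Schwarz inequality give
\[
\Big|\int_{D_1}\psi\,dx\Big|\le C\int\frac{V|F|}{1+|x-x_1|}\,dx\lesssim k^{1/2}\|F\| .
\]
As in Lemma \ref{bounds}(3), the radial component of $\int_{D_1}\partial u_1$ is at least $ck$. So $\ell_2(h)=0$ implies
\[
|b|\lesssim k^{-1/2}\|F\|.
\]

On $r\le2k$ we have $|\partial^2u_1|\le CV$ and $\int(1+s)^{-2}V^2dx\lesssim k$. Hence \eqref{psi2} also holds with $\xi$ in place of $\psi$. On the same region $V\ge c(1+s)/s$, so
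\[
\frac{|\partial v|}s\le C\Big(\frac{|b|}s+\frac{|\partial\xi|}{1+s}+\frac{|\xi|}{s(1+s)}\Big).
\]
Since $\int_{r\le2k}s^{-2}dx\lesssim k$, Lemma \ref{hardy}(3) bounds the $L^2$ norm of the right side there by $\tO(\|F\|)$. On $r\ge2k$ we have
\[
\frac{|\partial v|}s\le\frac Ck\Big(|\partial\psi|+\frac{|\psi|}r+\frac{|b|k^2}{r^2}\Big),
\]
and we use \eqref{psi1}. This proves \eqref{goal}.

\

(3). The third model is a quotient of Gaussian $\RR^4$, where $Q(h)=\int|\nabla h|^2e^{-f}$. The constant circle-invariant symmetric tensors are spanned by the metric and the Hessians of the three components of $x$. So the Gaussian mean of an invariant $h$ is a multiple $\ell_3(h)$ of the metric.

If $\ell_3(h)=0$, the Gaussian Poincar\'e inequality gives $\lambda\int|h|^2e^{-f}\le CQ(h)$. Hardy's inequality in $\RR^4$, applied to $\chi(\sqrt\lambda\rho)h$, then gives $\int\rho^{-2}|h|^2e^{-f}\le CQ(h)$. \qed

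\

\begin{prop}\label{gap}
There is a closed subspace of $\EE$ of codimension two on which $\|h\|_\EE^2\lesssim Q(h)$.
\end{prop}

\Pf. Because of the Gaussian weight, $N$ is a compact form on $\EE$. Also $Q\ge\|\cdot\|_\EE^2-CN$. So the problem $L_fh=\mu w^{-2}h$ has discrete spectrum, and it suffices to show that its third eigenvalue exceeds $\mu_0=(\log k)^{-A}$ for some fixed $A$. The constants below do not depend on $A$, provided $A$ is large and $k$ is large in terms of $A$.

We first show that an eigentensor $h$ with $\mu\le\mu_0$ and $N(h)=1$ is small on the overlaps of the $\Omega_i$. Let $(r_-,r_+)$ be $(k^{1/4},k^{3/4})$ or $(k^{5/4},k^{7/4})$. Put
\[
\eta=\min\{(r/r_-)^{1/4},\ (r_+/r)^{1/4}\}-1\quad\text{on }r_-\le r\le r_+,
\]
and $\eta=0$ elsewhere. Then
\[
Q(\eta h)=\mu N(\eta h)+\int|\nabla\eta|^2|h|^2e^{-f}.
\]
On these annuli $f$, $r^2H|\Rm|$ and $\mu_0r^2Hw^{-2}$ are $o(1)$, and $r^2|\partial\eta|^2\le\frac18(\eta^2+1)$. Kato's inequality and Hardy's inequality in $\RR^3$, with its constant $\frac14$, give
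\[
\Big(\frac14-\frac18-o(1)\Big)\int\frac{\eta^2|h|^2}{r^2}\,dx\le C\int_{r_-\le r\le r_+}\frac{|h|^2}{r^2}\,dx\lesssim1 .
\]
On the overlaps $\eta\ge ck^{1/16}$, so there $\int r^{-2}|h|^2dx\lesssim k^{-1/8}$.

Take radial cutoffs $\eta_i$ supported in $\Omega_i$, with $\sum\eta_i^2=1$ and $|\partial\eta_i|\le C/r$. Suppose there are three eigenvalues at most $\mu_0$. Then some combination $h$ of the eigentensors has $N(h)=1$ and $\ell_2(\eta_2h)=\ell_3(\eta_3h)=0$. By Lemma \ref{models},
\[
1=\sum_iN(\eta_ih)\lesssim\sum_iQ(\eta_ih)=Q(h)+\sum_i\int|\nabla\eta_i|^2|h|^2e^{-f}\le\mu_0+\tO(k^{-1/8}).
\]
This is impossible if $A$ is large. \qed

\

The two remaining directions are approximately
\[
\nu_1=k^{-3/2}\kappa,\qquad\nu_2=k^{-1}g_0 .
\]
By Lemma \ref{bounds}, $\|\nu_i\|_\EE\lesssim1$ and
\begin{equation}\label{null}
|Q(\nu_i,h)|\lesssim k^{-1}\|h\|_\EE .
\end{equation}
To see \eqref{null}, note that $|L\kappa|\lesssim w^{-2}$ on $r\le k/4$, that $|L\kappa|\lesssim k^{-2}w^{-2}$ on $k^2/2\le r\le k^2$, and that $L\kappa=0$ elsewhere. The drift term is $\tO(\lambda\sigma^2)$ for $r\le k$ and $\tO(\lambda k^2/r^2)$ for $r\ge k$. Hence $\int w^2|L_f\kappa|^2\lesssim k$. Similarly $L_fg_0=-2\Ric$ and $\int w^2|\Ric|^2\lesssim k^{-1}$.

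We compensate for these directions by
\[
\zeta_1=k^{-3/2}\chi(2s)\kappa,\qquad\zeta_2=\delta^*Y,\qquad Y=k^{-4}(\chi_{2k^2}-\chi_{k^2})\nabla u .
\]
The pairings $\int\langle\zeta_i,\nu_j\rangle e^{-f}$ vanish for $i\ne j$, by Lemma \ref{bounds}(3) and (4). For $i=j$ they are $\approx1$. When $i=1$ this follows from $|\kappa(x_j)|\ge ck$ and the bound on $\nabla\kappa$. When $i=2$ it follows from
\[
\int(\dv Y)\,e^{-f}=\lambda\int\langle Y,\nabla u\rangle e^{-f}\approx k.
\]

Fix $\alpha\in(0,1)$. Let $[T]_{j,\alpha}(p)$ be the scale-invariant $C^{j,\alpha}$ norm of $T$ on the ball of radius $w(p)$ about $p$, pulled back by the exponential map. Define
\[
\|h\|_{2,\alpha}=\sup\varpi^{-1}[h]_{2,\alpha},\qquad\|F\|_{0,\alpha}=\sup\varpi^{-1}w^2[F]_{0,\alpha}.
\]
Then $\|\zeta_i\|_{0,\alpha}\lesssim1$. Since $\int\varpi^2w^{-2}e^{-f}\lesssim1$, we have $\|h\|_\EE\lesssim\|h\|_{2,\alpha}$ and
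\begin{equation}\label{dual}
\Big|\int\langle F,h\rangle e^{-f}\Big|\lesssim\|F\|_{0,\alpha}\|h\|_\EE .
\end{equation}

\begin{prop}\label{inverse}
For every invariant $F$ with $\|F\|_{0,\alpha}<\infty$, there are unique $h\in\EE$ and $c_1,c_2\in\RR$ such that
\[
\tfrac12L_fh=F+c_1\zeta_1+c_2\zeta_2,\qquad\int\langle h,\zeta_i\rangle e^{-f}=0\quad(i=1,2).
\]
Moreover $\|h\|_{2,\alpha}+|c_1|+|c_2|\lesssim\|F\|_{0,\alpha}$.
\end{prop}

\Pf. Let $h\ne0$ satisfy the two orthogonality conditions. Some nonzero $h'=a_0h+a_1\nu_1+a_2\nu_2$ lies in the subspace of Proposition \ref{gap}. Pairing with $\zeta_i$ gives $|a_1|+|a_2|\lesssim\|h'\|_\EE$, and hence $|a_0|\|h\|_\EE\lesssim\|h'\|_\EE$. By \eqref{null},
\[
\|h'\|_\EE^2\lesssim Q(h')=a_0^2Q(h)+\tO(k^{-1})\|h'\|_\EE^2 .
\]
Thus $a_0\ne0$ and $\|h\|_\EE^2\lesssim Q(h)$.

The Lax-Milgram theorem and \eqref{dual} now give a unique solution. If $\|F\|_{0,\alpha}=1$, then $\|h\|_\EE\lesssim1$, and testing against $\nu_i$ gives $|c_i|\lesssim1$.

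For $r\le8k^2$ we have $e^{-f}\ge c$ and $w|\nabla f|\lesssim1$, so interior elliptic estimates apply at scale $w$. By \eqref{norm}, the mean of $|h|^2$ over a ball of that size is $\tO((1+d)^{-1})$. When $s\le k/4$, the rotations in $\Gamma$ produce at least $ck/(1+s)$ disjoint copies of the ball, and the bound improves to $\tO(k^{-1})$. In both cases the mean is $\tO(\varpi^2)$. So $[h]_{2,\alpha}\lesssim\varpi$ for $r\le8k^2$.

For $r\ge k^2$ we use Cartesian coordinates $y$ on the cone. There $\varpi\approx k^{-1}$, $\lambda\rho^2\ge c$, and
\[
(-\Delta+\lambda y\cdot\nabla)h=F',\qquad F'=\tO(k^{-1}\rho^{-2}).
\]
Since $(-\Delta+\lambda y\cdot\nabla)\big(-(\lambda\rho^2)^{-1}\big)=2\rho^{-2}$, the weak maximum principle in the Gaussian $H^1$ space gives $|h|\lesssim k^{-1}$.

For $t\le0$, the components of $h\big(y/\sqrt{1-2\lambda t}\big)$ solve the heat equation with source
\[
(1-2\lambda t)^{-1}F'\big(y/\sqrt{1-2\lambda t}\big).
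\]
This source is $\tO(k^{-1}|y|^{-2})$ in scale-invariant spatial H\"older norms. At a point with $r\ge4k^2$, the equation holds on a backward parabolic cylinder of radius $c\rho$. The interior Schauder estimate for the heat equation bounds the spatial $C^{2,\alpha}$ norm of a solution by its supremum and the spatial $C^\alpha$ norm of the source \cite{Br}. It gives $[h]_{2,\alpha}\lesssim k^{-1}$. \qed

\section{Proof of Theorem \ref{main} and Theorem \ref{scalar}}

We first solve the soliton equation up to a multiple of $\zeta_1$. Let $Z(h)$ be the vector field dual to $-\dv h+\frac12d\tr h$, computed with $g_0$.

\begin{prop}\label{nonlinear}
For each $\lambda\in[2k^{-3},8k^{-3}]$ there are a smooth invariant metric $g=g_0+h$ and constants $c_1,c_2$ such that
\begin{equation}\label{almost}
\Ric_g+\tfrac12\mathcal L_Xg-\lambda g=c_1\zeta_1,\qquad X=\lambda\nabla u+Z(h)-c_2Y,
\end{equation}
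and $\|h\|_{2,\alpha}+|c_1|+|c_2|\lesssim k^{-1/2}$. The number $c_1$ depends continuously on $\lambda$.
\end{prop}

\Pf. Put $E=\Ric_{g_0}+\lambda\kappa$. By Lemma \ref{bounds}, $\|E\|_{0,\alpha}\lesssim k^{-1/2}$. By the usual linearization of the Ricci tensor, \eqref{almost} is
\[
\tfrac12L_fh=-E-\tfrac12(E\circ h+h\circ E)-\mathcal Q(h,c_2)+c_1\zeta_1+c_2\zeta_2 .
\]
Here $\mathcal Q$ consists of the nonlinear part of the Ricci tensor and $\frac12\mathcal L_{Z(h)-c_2Y}h$. The unbounded field $\nabla u$ does not occur in $\mathcal Q$.

As $\varpi\le2$, on the ball $\|h\|_{2,\alpha}+|c_2|\le k^{-1/3}$ the map $\mathcal Q$ has Lipschitz constant $\tO(k^{-1/3})$ in our norms. Proposition \ref{inverse} and the contraction principle give a unique solution in this ball satisfying the orthogonality conditions, with the stated bound. It is smooth by elliptic regularity.

If $\lambda_i\to\lambda$, the solutions subconverge locally in $C^2$ to a solution in the same ball. The orthogonality conditions pass to the limit because the $\zeta_i$ have compact support. Uniqueness gives the continuity. \qed

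\

Write $\varepsilon=k^{-1/2}\varpi$ and $Z=Z(h)$. Then
\begin{equation}\label{apriori}
|h|+w|\nabla h|+w^2|\nabla^2h|+w|Z|+w^2|\Ric_g|\lesssim\varepsilon .
\end{equation}
Near the ring we need a better bound for $Z$.

By Lemma \ref{hardy}(1), the function $B$ is bounded and $-\Delta B\approx w^{-2}$ on $r\le k^2/2$. Schauder estimates give $w|\nabla B|+w^2|\nabla^2B|\lesssim1$ on $r\le2k^{3/2}$. On that region $|h|+w|X|\lesssim k^{-1/2}$, so
\begin{equation}\label{barrier}
-\Delta_gB\approx w^{-2},\qquad-\Delta_gB+X(B)\approx w^{-2}\qquad(r\le2k^{3/2}).
\end{equation}

\begin{lemma}\label{gauge}
On $r\le k$ we have $|X|+|Z|\lesssim k^{-2}+k^{-1/2}|c_1|$.
\end{lemma}

\Pf. The contracted Bianchi identity, applied to \eqref{almost}, gives
\begin{equation}\label{bianchi}
\Delta_gX+\Ric_g(X)=2c_1\dv_g\overline{\zeta_1}.
\end{equation}
With $m=\sup_{r\le k}|X|$, Kato's inequality yields
\[
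-\Delta_g|X|\lesssim k^{-1/2}(m+|c_1|)\,w^{-2}\qquad(r\le k).
\]
On $r=k$ we have $|X|\lesssim k^{-2}$ by \eqref{apriori}. Comparison with $B$ gives $m\lesssim k^{-2}+k^{-1/2}(m+|c_1|)$, and we absorb $m$. Finally $\lambda|\nabla u|\lesssim k^{-2}$ on $r\le k$. \qed

\

The next proposition determines the sign of $c_1$.

\begin{prop}\label{balance}
There is a number $m_\lambda\approx k^{3/2}$ such that
\[
m_\lambda c_1=2\pi^2k^3\lambda-8\pi^2+o(1)\qquad\text{as }k\to\infty .
\]
\end{prop}

\Pf. Let $\eta=\chi_{k^{3/2}}$, and let $\xi$ be the fixed vector field $\nabla^{g_0}u$. For any metric $g$ put
\[
G_g=\Ric_g-\tfrac12R_g\,g,\qquad\kappa_g=\tfrac12\mathcal L_\xi g-g .
\]
Since $G_g$ is divergence-free and has trace $-R_g$,
\begin{equation}\label{P}
\mathcal P(g):=\int\eta\,\langle G_g,\kappa_g\rangle_g\,dv_g=\int\big(\eta R_g-G_g(\xi,\nabla^g\eta)\big)\,dv_g .
\end{equation}
We evaluate $\mathcal P(g_0+h)$ in two ways.

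\

(1). By Lemma \ref{integrals}, the second expression in \eqref{P} gives $\mathcal P(g_0)=-8\pi^2+O(k^{-1})$. Since $|\xi||\nabla\eta|\lesssim1$, the terms of that expression that are at least quadratic in $h$ are bounded by
\[
\int_{r\le2k^{3/2}}\varepsilon^2w^{-2}\lesssim k^{-1}.
\]
After integration by parts, the linear term is $-\int\eta\langle G_{g_0},h\rangle$ plus an integral over the annulus $k^{3/2}\le r\le2k^{3/2}$. The former is $\tO(k^{-1})$ by Lemma \ref{bounds}(2).

The integral over the annulus is unchanged if we cut $h$ off outside a slightly larger annulus. Call the cut-off tensor $\tilde h$. The metric $g_0$ is Ricci-flat on its support, so by the first expression in \eqref{P} this integral equals $\int\eta\langle G'(\tilde h),\kappa\rangle$. There $\varepsilon\approx k^{-5/4}$, $|\kappa|\lesssim k^{-1}$ and $\int w^{-2}\approx k^{3/2}$, so it is $\tO(k^{-3/4})$. Therefore
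\begin{equation}\label{way1}
\mathcal P(g)=-8\pi^2+o(1).
\end{equation}

\

(2). On the support of $\eta$, equation \eqref{almost} reads $\Ric_g=-\lambda\kappa_g-\frac12\mathcal L_Zg+c_1\zeta_1$. Also $\langle G_g,\kappa_g\rangle=\langle\Ric_g,\overline{\kappa_g}\rangle$. Hence, with all operations taken in $g$,
\begin{equation}\label{way2}
\mathcal P(g)=-\lambda\int\eta\langle\kappa_g,\overline{\kappa_g}\rangle+\int\langle Z,\dv(\eta\,\overline{\kappa_g})\rangle+c_1\int\langle\zeta_1,\overline{\kappa_g}\rangle .
\end{equation}
By Lemma \ref{bounds}(3) and \eqref{apriori},
\[
|\kappa_g-\kappa|+w|\nabla(\kappa_g-\kappa)|\lesssim\sigma\varepsilon .
\]

On $r\le2k^{3/2}$, the integrals of $\sigma\varepsilon|\kappa|$, $\sigma^2\varepsilon^2$ and $(\tr\kappa)^2$ are $\tO(k^2)$. By Lemma \ref{integrals}, the first term of \eqref{way2} is therefore $-2\pi^2k^3\lambda+o(1)$.

For the second term, Lemma \ref{bounds}(4) gives
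\[
\int_{r\le k}|\dv_g\overline{\kappa_g}|\lesssim\int_{r\le k}\Big(\frac{\sigma\varepsilon}w+\frac1{(1+r)^2}\Big)\lesssim k .
\]
By Lemma \ref{gauge}, the region $r\le k$ contributes $\tO(k^{-1}+k^{1/2}|c_1|)$. The region $r\ge k$ contributes at most
\[
\tO\Big(\int_{k\le r\le2k^{3/2}}\frac\varepsilon w\Big(\frac\varepsilon w+|\kappa||\nabla\eta|\Big)\Big)=\tO(k^{-3/4}).
\]

The third term is $c_1\big(\int\langle\zeta_1,\kappa\rangle+\tO(k^{1/2})\big)$, and $\int\langle\zeta_1,\kappa\rangle\approx k^{3/2}$. Comparing with \eqref{way1} proves the proposition. \qed

\

\Pf\ of Theorem \ref{main}. By Proposition \ref{balance}, $c_1<0$ at $\lambda=2k^{-3}$ and $c_1>0$ at $\lambda=8k^{-3}$. So $c_1=0$ for some $\lambda$ in between, necessarily $\lambda=(4+o(1))k^{-3}$. For this $\lambda$,
\[
\Ric_g+\tfrac12\mathcal L_Xg=\lambda g .
\]
The metric $g$ is uniformly equivalent to $g_0$, hence complete, and its curvature is $O(\rho^{-2})$ on the end. The field $X$ grows linearly, so it is complete.

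Naber \cite{Na} proved that a complete shrinking soliton with bounded curvature is a gradient shrinking soliton. Munteanu and J. Wang \cite{MW} proved that a shrinker whose Ricci curvature tends to zero at infinity is smoothly asymptotic to a cone. With the description of $M$ in Section 2, this proves (1) and (2).

Near the origin and near $x_1$, the metric $g_0$ is modeled on Taub-NUT metrics of opposite orientations. So at these two fixed points its curvature has norm at least $c$ and lies, up to $o(1)$, in opposite halves of the Weyl tensor. By \eqref{apriori} the same is true of $g$. Thus each of $W^+$ and $W^-$ has, somewhere, an eigenvalue larger than $R/6$. This says that neither $\mathfrak R^+$ nor $\mathfrak R^-$ is two-nonnegative.

A shrinker has $R\ge0$ \cite{Ch}, and a K\"ahler surface with $R\ge0$ has two-nonnegative $\mathfrak R^+$. So $g$ is not K\"ahler for either orientation. It does not split off a line, since its curvature decays and is not zero. A proper connected subgroup of $SO(4)$ fixes a nonzero element of $\RR^4$, $\wedge^+$ or $\wedge^-$. As $M$ is simply-connected, the holonomy group is $SO(4)$. \qed

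\

\Pf\ of Theorem \ref{scalar}. We keep the scale $\lambda\approx k^{-3}$. Since $c_1=0$, Lemma \ref{gauge} and \eqref{apriori} give $|X|\lesssim k^{-2}$ on $r\le2k$. Interior estimates for \eqref{bianchi} then give $|\nabla X|\lesssim k^{-2}w^{-1}$ on $r\le k$. Using the soliton equation there, and \eqref{apriori} elsewhere, we obtain
\[
|\Ric_g|\lesssim k^{-2}w^{-1}\ \ (r\le k^{3/2}),\qquad|\Ric_g|\lesssim k^{-15/4}\ \ (r\ge k^{3/2}).
\]
The scalar curvature is nonnegative and satisfies
\[
-\Delta_gR+X(R)+2\lambda R=2|\Ric_g|^2 .
\]
Hence $-\Delta_gR+X(R)\lesssim k^{-4}w^{-2}$ on $r\le k^{3/2}$. Comparison with $B$, using \eqref{barrier}, gives $R\lesssim k^{-15/4}$ on all of $M$.

After rescaling to $\lambda=\frac12$ we get $R\lesssim k^{-3/4}$, which is at most $k^{-1/2}$ for large $k$. If $R$ vanished somewhere, the strong maximum principle would give $\Ric_g=0$. Then $g$ would be the flat Gaussian shrinker, contradicting $b_2(M)=k$. \qed

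\section{Appendix: Proof of the Hardy inequalities}

We prove Lemma \ref{hardy}.

\

(1). For $D\ge1$, the set $\{d<2D\}$ meets a ball of radius $\varrho$ in volume at most $C\min\{\varrho^3,\varrho D^2\}$. Summing over dyadic $\varrho$, the set $\{D\le d<2D,\ r\le k^2\}$ contributes at most $C\log k$ to $B(x)$. There are $O(\log k)$ dyadic values of $D$. The balls $D_j$ contribute at most $C\sum_j(1+|x-x_j|)^{-1}\le C\log k$. So $B\le C(\log k)^2$.

\

(2). Since $B$ is positive and superharmonic,
\[
\int\frac{-\Delta_0B}B\,\xi^2dx\le\int|\partial\xi|^2dx .
\]
By (1), this controls $\int_{r\le k^2}d^{-1}(1+d)^{-1}\xi^2dx$. On each $D_j$ we add the classical inequality
\[
\int_{D_j}\frac{\xi^2}{|x-x_j|^2}\,dx\le C\int_{D_j}(|\partial\xi|^2+\xi^2)\,dx ,
\]
and on $r\ge k$ we use $\int r^{-2}\xi^2dx\le4\int|\partial\xi|^2dx$.

\

(3). Let $t$ be the distance to the circle through $x_1,\dots,x_k$. Consecutive points are at distance close to $\pi$, so $1+t$ and $1+s$ are uniformly comparable. Cut the tube $\{t\le4\}$ into $k$ congruent pieces, each containing one $D_j$. The Poincar\'e inequality on each piece, with the classical inequality in (2), gives
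\[
\int_{t\le4}s^{-2}\xi^2dx\le C\int_{t\le4}|\partial\xi|^2dx .
\]
For $t\le k/4$, the volume element along rays normal to the circle is comparable to $t\,dt$. On each ray we have the one-dimensional Hardy inequality
\[
\int_2^{k/4}\xi^2\,t^{-3}dt\le C\int_2^4\xi^2dt+C\int_2^{k/4}|\partial_t\xi|^2\,t^{-1}dt .
\]
Integrating over the rays proves the claim on $\{t\le k/4\}$. On the remaining region $\{t\ge k/8,\ r\le2k\}$, the function $1+s$ is comparable to $k$. We finish with the Poincar\'e inequality at scale $k$, using the bound already obtained on $\{k/8\le t\le k/4\}$. \qed

\end{document}
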